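\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\emm}{\mathrm{e}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\RNC}{\mathsf{RNC}}
\newcommand{\NC}{\mathsf{NC}}
\let\epsilon\varepsilon

\title{Sampling from the random cluster model on all graphs at all temperatures in polylogarithmically many rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Phase coexistence makes local Markov chains for the random cluster model exponentially slow. On random regular graphs, a good choice of starting state removes this obstacle. On general graphs the problem is \#BIS-hard, and it was not known how to sample in a small number of steps even when the edge marginals are available for free. The best bound for such samplers, which holds for arbitrary distributions on $n$ bits, was $\widetilde O(\sqrt n)$ adaptive rounds. Polylogarithmic bounds needed a covariance condition that fails at a first-order transition.

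We show that $O(\log^5 (n/\epsilon))$ rounds of approximate marginal queries suffice to sample within total variation distance $\epsilon$. This holds for every graph, every real $q\geq 1$ and every temperature, and in fact for every log-supermodular distribution on $n$ bits. As a consequence, approximate counting and sampling for the weighted random cluster model are equivalent under parallel reductions, on any class of graphs.

The algorithm is a stochastic localisation in which each variable has its own clock, whose speed is set by the variable's response to a uniform external field. The main step is to prove that, for a log-supermodular measure, bounds on these responses at a \emph{single} point persist with high probability along the localisation.
\end{abstract}

\section{Introduction}

The random cluster model is a standard example of a distribution with a first-order phase transition. Near the transition, typical configurations belong to one of several phases, and local dynamics need exponential time to pass between them. Much recent work asks when such bottlenecks are a real obstacle to sampling and when they are a defect of the particular algorithm. We study this question on arbitrary graphs.

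We first fix the model. Let $G=(V,E)$ be a graph with $n=|E|$ edges, let $q\geq 1$ be real, and let $\lambda=(\lambda_e)_{e\in E}$ be positive edge weights. The \emph{random cluster (RC) distribution} gives a set $F\subseteq E$ probability proportional to
\[
q^{c(F)}\prod_{e\in F}\lambda_e,
\]
where $c(F)$ is the number of components of $(V,F)$. The sum of these weights is the partition function. The model at inverse temperature $\beta$ has $\lambda_e=\emm^\beta-1$ for all $e$. For integer $q$, colouring the components of $F$ independently and uniformly gives the ferromagnetic Potts model \cite{ES,Grimmett}.

On the random regular graph there are just two phases, and each is reached by starting Glauber dynamics from one of the two extreme configurations. Galanis, Goldberg and Smolarova \cite{GGS} proved this for large $q$, building on Helmuth, Jenssen and Perkins \cite{HJP}. Galanis and \v{S}tefankovi\v{c} \cite{GS} have now extended it to every $q>2$. A general graph is much worse. It can contain many regions of different sizes, each with its own transition, which interact with one another. Goldberg and Jerrum \cite{GJ} used such regions to show that approximating the partition function is \#BIS-hard for $q>2$.

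There are therefore two difficulties on general graphs. The first is to find the relative weights of the phases, which is a counting problem. The second is to generate a sample once these weights can be computed. The classical solution of the second \cite{JVV} fixes the edges one at a time, in $n$ steps that each depend on the previous ones. On the random regular graph, Glauber dynamics needs only $O(\log n)$ updates per edge in the regimes where its optimal mixing time is known. We ask whether a comparably short procedure exists on every graph, or whether interacting phase transitions force a long sequence of dependent decisions.

To make this precise, a \emph{marginal query} with accuracy $\alpha$ specifies new edge weights $\lambda'$ for the same $G$ and $q$. Its answer gives, for each edge $e$, the probability that $e\in F$ under these weights, within an additive error $\alpha$. A \emph{round} is a batch of queries that are all submitted before any of them is answered.

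\begin{theorem}\label{thm:main}
There is a randomised algorithm with the following property, for every graph with $n\geq 2$ edges, every $q\geq 1$, all positive edge weights and every $\epsilon\in(0,1/2)$. It makes $O(\log^5(n/\epsilon))$ rounds of marginal queries, and its output is within total variation distance $\epsilon$ of the RC distribution.

Each round has $(n/\epsilon)^{O(1)}$ queries, of accuracy $(\epsilon/n)^{O(1)}$. All implied constants are absolute.
\end{theorem}

The only property of the model that we use is the FKG lattice condition. A function $w:\{-1,1\}^n\to[0,\infty)$, not identically zero, is \emph{log-supermodular} if
\[
w(x\wedge x')\,w(x\vee x')\geq w(x)\,w(x')\qquad\text{for all }x,x'.
\]
For a \emph{field} $y\in\R^n$, let $\pi_y(x)\propto w(x)\emm^{y\cdot x}$, and let $m(y)\in[-1,1]^n$ be the mean of $\pi_y$. A marginal query at $y$ asks for an approximation of $m(y)$ in the maximum norm.

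\begin{theorem}\label{thm:general}
For every log-supermodular $w$ on $\{-1,1\}^n$ with $n\geq 2$, and every $\epsilon\in(0,1/2)$, one can sample within total variation distance $\epsilon$ of $\pi_0$ using $O(\log^5(n/\epsilon))$ rounds of marginal queries. The number of queries, the inverse of their accuracy, and the norms of the queried fields are at most $(n/\epsilon)^{O(1)}$. The remaining computation takes $\log^{O(1)}(n/\epsilon)$ time on $(n/\epsilon)^{O(1)}$ processors.
\end{theorem}

Zero weights are allowed. So Theorem~\ref{thm:general} also covers independent sets in bipartite graphs (after complementing one side) and downsets of partial orders, as well as ferromagnetic Ising models with arbitrary fields.

Say that a sampler with error $\epsilon$, or an approximation scheme with relative error $\epsilon$, is in $\RNC$ if it runs in $\log^{O(1)}(N/\epsilon)$ time on $(N/\epsilon)^{O(1)}$ processors, where $N$ is the length of the input. We obtain a parallel form of the equivalence between counting and sampling.

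\begin{corollary}\label{cor:equiv}
Fix a rational $q\geq1$ and any class of graphs. The RC model on this class, with arbitrary positive rational edge weights, has an $\RNC$ sampler if and only if its partition function has an $\RNC$ approximation scheme.
\end{corollary}

For example, the Pfaffian formula then gives an $\RNC$ sampler for $q=2$ on all planar graphs at all temperatures, including criticality; see Section~\ref{sec:cor}.

The proof also has an interpretation in terms of Markov chains. It breaks the task of sampling into $O(\log^4(n/\epsilon))$ stages, and each stage draws new edge weights from the stationary law of a Langevin dynamics. On every graph, this dynamics converges in the maximum norm in logarithmic time from any starting point (Lemma~\ref{lem:langevin}).

We stress what is not proved here. We remove the second of the two difficulties above, but not the first. In particular, we do not give a polynomial-time algorithm for the Potts model on general graphs, since answering the marginal queries is itself \#BIS-hard when $q>2$.

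\subsection{Further related work}

Anari, Gao and Rubinstein \cite{AGR} showed that any distribution on $n$ variables can be sampled in $\widetilde O(n^{2/3})$ rounds of conditional marginal queries, and that $\widetilde\Omega(n^{1/3})$ rounds are needed in general. The upper bound was improved to $\widetilde O(n^{1/2})$ in \cite{Auto}, which also treats queries with external fields. To our knowledge this was the best bound for the RC model on general graphs. The lower bound of \cite{AGR} concerns queries that pin variables, so it is not in exactly our model. Polynomial lower bounds for score-based samplers are given by Kou and Wang \cite{KW}.

The closest result to ours is by Anari, Huang, Liu, Vuong, Xu and Yu \cite{AHL}. They combine stochastic localisation \cite{Eldan,CE,EM} with Picard iteration, and we follow this plan; see also \cite{SL,ACV}. They obtain polylogarithmically many rounds under a stability assumption on $\pi_y$ for \emph{all} fields $y$, which amounts to a uniform bound on the covariance matrix. No such bound holds for the RC model: at the transition on a random regular graph, the covariance matrix has an eigenvalue of order $n$. Parallel samplers based on localisation are also known for Ising models with a non-zero field or weak interactions \cite{CLYZ}, and for $p$-spin models \cite{ADH}. For the reduction in the opposite direction, from counting to sampling, see \cite{HKLYZ}.

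Several other ideas in the proof come from earlier work. Conditioning two independent samples on their sum is known as \emph{folding}, and its use in correlation inequalities is developed in \cite{BG,Gandolfi}. Pairs of independent samples are also central to \cite{GS}. Lemma~\ref{lem:chain} is a continuous form of the greedy bound for submodular functions \cite{Lovasz}. Lemma~\ref{lem:gradient} is modelled on Talagrand's level-one inequality \cite{Talagrand}, and controlling a localisation up to a stopping time goes back to Eldan \cite{Eldan}. What is new here is the stability result (Theorem~\ref{thm:stable}) and the choice of clocks that guarantees progress (Theorem~\ref{thm:progress}).

\subsection{Recent results of Liu and Yin}

Liu and Yin \cite{LY} recently gave algorithms for counting and sampling with positive log-supermodular weights that run in time $\exp(\widetilde O(n^{1/3}))$. They need only to evaluate $w$, and so they address the counting difficulty that we leave to the oracle. Their sampler walks on the self-reduction tree, which has depth $n$. The two results are incomparable, and their proofs are different.

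\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Encode $F\subseteq E$ by setting $x_e=1$ if $e\in F$ and $x_e=-1$ otherwise. For $q\geq1$ the RC weights are log-supermodular \cite{Grimmett}, and a field $y$ replaces $\lambda_e$ by $\lambda_e\emm^{2y_e}$. Theorem~\ref{thm:main} is therefore a special case of Theorem~\ref{thm:general}, and from now on $w$ is an arbitrary log-supermodular function. Let
\[
\varphi(y)=\log\sum_x w(x)\emm^{y\cdot x},
\]
so that $m=\nabla\varphi$. We write $\one$ for the all-ones vector. Inequalities and square roots of vectors, and products of vectors written without a dot, are coordinatewise.

Let $J=\lceil 4\log_2(n/\epsilon)\rceil+J_0$, where $J_0$ is a sufficiently large absolute constant. We use the parameters
\[
\delta=2^{-J},\qquad \Hc=\{2^j: -J\leq j\leq J+1\},\qquad \tau=2^{-17}J^{-2},\qquad \gamma=\frac{\tau}{128|\Hc|},\qquad R=\Big\lceil \frac{3J}{\gamma}\Big\rceil .
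\]
Note that $R=O(J^4)$. The oracle's answer at $y$ is a vector $\widetilde m(y)\in[-1,1]^n$ with $\|\widetilde m(y)-m(y)\|_\infty\leq\delta^2$. It may depend on the query and on the oracle's own coins. We work with real numbers until Appendix~\ref{app:precision}.

\subsection{Localisation with individual clocks}

Given a field $y$ and \emph{rates} $a\in(0,\infty)^n$, let $(Y_t)$ be the solution of
\begin{equation}\label{eq:sde}
\mathrm{d}Y_t=a\,m(Y_t)\dd t+\sqrt a\dd B_t,\qquad Y_0=y,
\end{equation}
where $B$ is a standard Brownian motion in $\R^n$. Since $m$ is Lipschitz, the solution exists and is unique. Its generator is $\Lc=\sum_j a_j\big(\tfrac12\partial_j^2+m_j\partial_j\big)$. The following standard facts are proved in Appendix~\ref{app:basic}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item\label{it:mono} $\partial_jm_i\geq0$ for all $i,j$. Hence $y\leq y'$ implies $m(y)\leq m(y')$.
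\item\label{it:mart} For each $x$, the process $\pi_{Y_t}(x)$ is a martingale.
\item\label{it:gen} For $s\in\R$, let $m^s(y)=m(y+s\one)$ and $\varphi^s(y)=\varphi(y+s\one)$. Then
\[
\Lc\, m_i^s=-\sum_ja_j\,(m_j^s-m_j)\,\partial_jm_i^s,\qquad
\Lc(\varphi^s-\varphi)=-\frac12\sum_ja_j\,(m_j^s-m_j)^2 .
\]
\end{enumerate}
\end{lemma}

By Item~\ref{it:mart}, we can move from $y$ to $Y_\tau$ without changing the distribution being sampled, whatever the rates are. We choose them according to how strongly each variable reacts to a uniform change of the field.

\begin{definition}\label{def:stable}
The \emph{response} of variable $i$ at scale $\eta\geq0$ is
\[
\Delta_i(y,\eta)=m_i(y+\eta\one)-m_i(y-\eta\one).
\]
For $K\in[\delta,\infty)^n$, the field $y$ is \emph{$K$-stable} if $\Delta_i(y,\eta)\leq K_i\eta$ for all $i$ and all $\eta\geq\delta$.

Let $k_i(y)=\max_{\eta\in\Hc}\Delta_i(y,2\eta)/\eta$. A vector $K$ is \emph{admissible at $y$} if $k_i(y)+\delta\leq K_i\leq k_i(y)+5\delta$ for all $i$. A \emph{stage} from $y$ with admissible $K$ runs \eqref{eq:sde} for time $\tau$, with $a_i=1/K_i$.
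\end{definition}

By monotonicity, $\Delta_i(y,\eta)$ lies in $[0,2]$ and is non-decreasing in $\eta$. Moreover,
\begin{equation}\label{eq:sandwich}
|m_i(z)-m_i(z')|\leq\Delta_i(y,\eta)\qquad\text{whenever }\|z-y\|_\infty\leq\eta\text{ and }\|z'-y\|_\infty\leq\eta .
\end{equation}
An admissible vector is found in one round. Query the fields $y\pm2\eta\one$ for $\eta\in\Hc$, use the answers to estimate $k_i(y)$, and add $3\delta$. The error in the estimate is at most $2\delta^2/\delta=2\delta$.

\subsection{Main ingredient: stability persists during a stage}

The rates are chosen from the responses at the start of the stage. The danger is that the random field $Y_t$ brings part of the system close to a transition that was not visible at the start. Most of our work goes into excluding this.

\begin{theorem}\label{thm:stable}
Consider a stage from any field $y$, with $K$ admissible at $y$. With probability at least $1-\delta^9$, the field $Y_t$ is $4K$-stable for all $t\in[0,\tau]$.
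\end{theorem}

Theorem~\ref{thm:stable} makes Picard iteration contract in the maximum norm, which gives the following.

\begin{lemma}\label{lem:simulate}
Given $y$ and an admissible $K$, one can generate a field whose law is within total variation distance $\sqrt{n\delta}$ of the law of $Y_\tau$, using $2J+1$ rounds of $\delta^{-5}$ queries each.
\end{lemma}

\subsection{Second ingredient: every stage makes progress}

Variables near a transition have very slow clocks, so we must show that they do not stay slow for long. Define
\begin{equation}\label{eq:potential}
D_\eta(y)=\varphi(y+\eta\one)+\varphi(y-\eta\one)-2\varphi(y)=\int_0^\eta\sum_i\Delta_i(y,s)\dd s,
\qquad
P(y)=\sum_{\eta\in\Hc}\frac{D_\eta(y)}{\eta^2}.
\end{equation}

\begin{theorem}\label{thm:progress}
Consider a stage from any field $y$, with $K$ admissible at $y$. Then
\[
\Eb\, P(Y_\tau)\leq(1-\gamma)P(y)+\gamma n\delta.
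\]
\end{theorem}

When $P$ is small, the measure is close to a point mass.

\begin{lemma}\label{lem:range}
For every $y$, we have $\tfrac14\sum_i\big(1-m_i(y)^2\big)\leq P(y)\leq 4n/\delta$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:general}}

The algorithm starts at $y=0$ and repeats the following $R$ times. It finds an admissible vector at $y$, and then replaces $y$ by the field given by Lemma~\ref{lem:simulate}. At the end it makes one more query and outputs $\hat x$, where $\hat x_i$ is the sign of $\widetilde m_i(y)$, with ties broken arbitrarily. The number of rounds is $R(2J+2)+1=O(J^5)$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
First consider the ideal algorithm, in which each stage is performed exactly. Let $y_0=0,y_1,\dots,y_R$ be its fields. Each admissible vector is chosen before the Brownian motion of its stage is drawn. So Lemma~\ref{lem:basic} gives $\Eb\,\pi_{y_R}=\pi_0$. By Theorem~\ref{thm:progress} and Lemma~\ref{lem:range},
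\[
\Eb\, P(y_R)\leq \emm^{-\gamma R}\cdot\frac{4n}{\delta}+n\delta\leq 2n\delta .
\]
Given $y_R$, draw $X\sim\pi_{y_R}$ independently of the oracle's last answer. Then $X$ has law $\pi_0$. Writing $m=m(y_R)$, we have $\hat x_im_i\geq|m_i|-2\delta^2$. Hence the conditional probability that $X_i\neq\hat x_i$ is
\[
\frac{1-\hat x_im_i}{2}\leq\frac{1-m_i^2}{2}+\delta^2 .
\]
By Lemma~\ref{lem:range} and a union bound, $\Pr(X\neq\hat x)\leq 2\,\Eb P(y_R)+n\delta^2\leq5n\delta$.

By Lemma~\ref{lem:simulate}, the real and ideal algorithms can be coupled stage by stage so that they agree except with probability $R\sqrt{n\delta}$. Appendix~\ref{app:precision} shows that bounding the fields and using finite precision adds at most $2\delta$ to the error, and it verifies the bound on the parallel running time. Since $\delta^{1/4}\leq\epsilon/n$, we have $\sqrt{n\delta}\leq\epsilon\delta^{1/4}$. For $J_0$ large, $R\delta^{1/4}\leq1/2$ and $7n\delta\leq\epsilon/2$. So the total error is at most $\epsilon$.
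\end{proof}

\subsection{Organisation of the rest of the paper}

Section~\ref{sec:outline} outlines the proof of Theorem~\ref{thm:stable}. Section~\ref{sec:ineq} proves the two inequalities on which it rests, and Section~\ref{sec:stable} completes the proof. Theorem~\ref{thm:progress} and Lemma~\ref{lem:range} are proved in Section~\ref{sec:progress}, Lemma~\ref{lem:simulate} in Section~\ref{sec:simulate}, and Corollary~\ref{cor:equiv} in Section~\ref{sec:cor}.

\section{Proof outline of the stability theorem}\label{sec:outline}

Stability involves only $O(nJ)$ quantities, one for each variable and each dyadic scale. By Lemma~\ref{lem:basic}, each response $\Delta_i(Y_t,\eta)$ is a supermartingale. This alone gives only Markov's inequality, which is far too weak for a union bound. We need to show that, as long as the field is stable, the response has volatility at most about $K_i\eta\sqrt J$.

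The response is a difference of two marginals, and either of them can be much more volatile than this. So we need a cancellation. We obtain it by writing the response as the expectation of a \emph{non-negative} function of the sum $X+X'$ of two independent samples, where the function does not depend on the field (Lemma~\ref{lem:fold}). The derivative of the response in a direction $v$ is then the covariance of this function with $v\cdot(X+X')$. If $v\cdot(X+X')$ is sub-Gaussian, the covariance is bounded by the mean of the function, up to a logarithmic factor.

It remains to deduce sub-Gaussian behaviour in every direction $v$ from stability, which concerns only the direction $\one$. Lemma~\ref{lem:chain} makes this comparison. One difficulty is that $X$ and $X'$ are drawn at the shifted fields $y\pm\eta\one$, and a transition can be located exactly there even when $y$ is stable. We avoid this by averaging over the shift (Lemma~\ref{lem:average}).

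Thus stability bounds the volatilities, and bounded volatilities preserve stability. A stopping time closes the argument.

\section{Two inequalities for log-supermodular measures}\label{sec:ineq}

\subsection{Comparison with uniform shifts}

For $y,v\in\R^n$, let
\[
\psi(y,v)=\varphi(y+v)-\varphi(y)-v\cdot m(y)=\log\Eb_{\pi_y}\emm^{v\cdot(X-m(y))}.
\]
By Jensen's inequality, $\psi(y,v)\geq0$.

\begin{lemma}\label{lem:chain}
For all $y,v\in\R^n$,
\[
\psi(y,v)\leq\sum_i\int_0^{v_i}\big(m_i(y+u\one)-m_i(y)\big)\dd u .
\]
\end{lemma}

\begin{proof}
Write $v=v^+-v^-$, where $v^+,v^-\geq0$ have disjoint supports. We go from $y$ to $y+v$ in two parts.

First follow the path $y-(v^-\wedge u\one)$ as $u$ increases from $0$. This point is at least $y-u\one$. By monotonicity of $m$, the derivative of $\varphi$ along the path is at most $-\sum_{i:\,v_i<-u}m_i(y-u\one)$.

Then follow the path $y-v^-+(v^+\wedge u\one)$. This point is at most $y+u\one$, so the derivative of $\varphi$ is at most $\sum_{i:\,v_i>u}m_i(y+u\one)$.

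Integrating both bounds gives $\varphi(y+v)-\varphi(y)\leq\sum_i\int_0^{v_i}m_i(y+u\one)\dd u$. Now subtract $v\cdot m(y)$.
\end{proof}

\begin{lemma}\label{lem:average}
If $y$ is $K$-stable, then for all $\eta\geq\delta$ and $v\in\R^n$,
\[
\frac1{2\eta}\int_{-\eta}^{\eta}\psi(y+s\one,v)\dd s\leq\sum_iK_iv_i^2 .
\]
\end{lemma}

\begin{proof}
Let $h_i(s)=m_i(y+s\one)$, which is non-decreasing in $s$. We claim that, for every real $u$,
\begin{equation}\label{eq:avg}
\frac1{2\eta}\int_{-\eta}^\eta|h_i(s+u)-h_i(s)|\dd s\leq2K_i|u| .
\end{equation}
If $|u|\geq\eta$, the integrand is at most $\Delta_i(y,2|u|)\leq2K_i|u|$. If $0\leq u<\eta$, the integral equals
\[
\int_0^u\big(h_i(\eta+t)-h_i(-\eta+t)\big)\dd t\leq u\,\Delta_i(y,2\eta)\leq2K_i\eta u .
\]
The case $-\eta<u<0$ is symmetric. This proves \eqref{eq:avg}.

Apply Lemma~\ref{lem:chain} at $y+s\one$ and average over $s$. By \eqref{eq:avg}, variable $i$ contributes at most $\int_0^{|v_i|}2K_iu\dd u=K_iv_i^2$.
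\end{proof}

\subsection{Folding}

\begin{lemma}\label{lem:fold}
For each $i$ and each $s\geq0$, there is a function $g:\{-2,0,2\}^n\to[0,2]$ such that, for every $y\in\R^n$,
\[
\Delta_i(y,s)=\Eb\, g(X+X'),
\]
where $X\sim\pi_{y+s\one}$ and $X'\sim\pi_{y-s\one}$ are independent.
\end{lemma}

\begin{proof}
The pair $(X,X')$ takes the value $(x,x')$ with probability proportional to
\begin{equation}\label{eq:pair}
w(x)\,w(x')\,\emm^{y\cdot(x+x')}\,\emm^{s\one\cdot(x-x')}.
\end{equation}
So its conditional law given $X+X'=S$ does not depend on $y$. Define $g(S)=\Eb[X_i-X_i'\mid X+X'=S]$ for the values $S$ of positive probability, and $g(S)=0$ otherwise. The identity in the statement and the bound $g\leq2$ are immediate. We must show that $g\geq0$.

Let $A=\{j:S_j=0\}$. Outside $A$, the two samples agree and are determined by $S$. In particular, $g(S)=0$ if $i\notin A$. On $A$, we have $X=\sigma$ and $X'=-\sigma$ for some $\sigma\in\{-1,1\}^A$. Let $w_S(\sigma)$ be the weight of the configuration that equals $\sigma$ on $A$ and $S/2$ elsewhere. The conditional law of $\sigma$ is proportional to
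\[
w_S(\sigma)\,w_S(-\sigma)\,\emm^{2s\one\cdot\sigma}.
\]
The function $w_S$ is log-supermodular. So is $\sigma\mapsto w_S(-\sigma)$, because negation exchanges $\wedge$ and $\vee$. Their product is therefore log-supermodular, and it is invariant under $\sigma\mapsto-\sigma$. Thus $\sigma_i$ has mean zero when $s=0$. By Item~\ref{it:mono} of Lemma~\ref{lem:basic}, applied to this product, the mean is non-negative when $s\geq0$. Since $X_i-X_i'=2\sigma_i$ for $i\in A$, we have $g(S)\geq0$.
\end{proof}

\section{Proving the stability theorem}\label{sec:stable}

We work with the averaged responses
\[
F_{i,\eta}(y)=\frac1\eta\int_\eta^{2\eta}\Delta_i(y,s)\dd s .
\]
These are smooth functions of $y$ with bounded derivatives, and
\begin{equation}\label{eq:F}
\Delta_i(y,\eta)\leq F_{i,\eta}(y)\leq\Delta_i(y,2\eta).
\end{equation}

\subsection{The gradient of a response}

\begin{lemma}\label{lem:gradient}
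If $y$ is $K$-stable, then for all $i$ and all $\eta\geq\delta$,
\[
\sum_j\frac{\big(\partial_jF_{i,\eta}(y)\big)^2}{K_j}\leq128\,J\,K_i^2\eta^2 .
\]
\end{lemma}

\begin{proof}
Let $M=2K_i\eta$, and note that $M\geq2\delta^2$. Fix $v\in\R^n$ and $s\in[\eta,2\eta]$. Take $g,X,X'$ from Lemma~\ref{lem:fold}, abbreviate $g(X+X')$ to $g$, and let $\bar g=\Eb g=\Delta_i(y,s)$. By stability, $\bar g\leq M$.

The function $g$ does not depend on $y$, so differentiating \eqref{eq:pair} gives
\[
v\cdot\nabla_y\Delta_i(y,s)=\Cov(g,W),\qquad\text{where }W=v\cdot(X+X').
\]
If $\bar g=0$, this covariance is zero. Otherwise $g/\bar g$ is a probability density, and the Gibbs variational inequality gives
\begin{align*}
\Cov(g,W)&\leq\bar g\log\Eb\,\emm^{W-\Eb W}+\Eb\big[g\log(g/\bar g)\big]\\
&\leq M\big(\psi(y+s\one,v)+\psi(y-s\one,v)\big)+\bar g\log(2/\bar g).
\end{align*}
The last term is at most $2JM$. Indeed, if $\bar g\geq2\delta^2$, then $\log(2/\bar g)\leq2J$. If $\bar g<2\delta^2$, then the term is at most $2\delta^2\log(\delta^{-2})$, since $t\log(2/t)$ is increasing on $(0,2/\emm)$.

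Now average over $s\in[\eta,2\eta]$. Using $\psi\geq0$, and then Lemma~\ref{lem:average} at scale $2\eta$, we obtain
\[
v\cdot\nabla F_{i,\eta}(y)\leq M\Big(\frac1\eta\int_{-2\eta}^{2\eta}\psi(y+s\one,v)\dd s+2J\Big)\leq M\Big(4\sum_jK_jv_j^2+2J\Big).
\]
This holds for every $v$. Let $Q$ be the sum in the statement of the lemma, and choose $v_j=\partial_jF_{i,\eta}(y)/(8MK_j)$. Then
\[
\frac{Q}{8M}\leq\frac{Q}{16M}+2JM,
\]
so $Q\leq32JM^2=128JK_i^2\eta^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}

\begin{proof}
By \eqref{eq:F} and admissibility, $F_{i,\eta}(y)\leq K_i\eta$ for all $i$ and all $\eta\in\Hc$. Let $T$ be the first time $t$ at which $F_{i,\eta}(Y_t)\geq2K_i\eta$ for some $i$ and some $\eta\in\Hc$.

We first check that $Y_t$ is $4K$-stable for $t\leq T$. If $\delta\leq\eta'\leq2/\delta$, choose $\eta\in\Hc$ with $\eta'\leq\eta<2\eta'$. By \eqref{eq:F} and continuity of the path,
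\[
\Delta_i(Y_t,\eta')\leq F_{i,\eta}(Y_t)\leq2K_i\eta\leq4K_i\eta'.
\]
If $\eta'>2/\delta$, then $\Delta_i(Y_t,\eta')\leq2\leq K_i\eta'$, because $K_i\geq\delta$. So it suffices to bound $\Pr(T\leq\tau)$.

For $s\geq0$ we have $m^{-s}\leq m\leq m^s$. Items~\ref{it:mono} and~\ref{it:gen} of Lemma~\ref{lem:basic} then give $\Lc m_i^s\leq0\leq\Lc m_i^{-s}$, and hence $\Lc F_{i,\eta}\leq0$. By It\^o's formula,
\[
F_{i,\eta}(Y_{t\wedge T})\leq F_{i,\eta}(y)+N^{i,\eta}_t,
\qquad\text{where }
N^{i,\eta}_t=\sum_j\int_0^{t\wedge T}\sqrt{a_j}\,\partial_jF_{i,\eta}(Y_u)\dd B_{u,j}.
\]
Recall that $a_j=1/K_j$. Applying Lemma~\ref{lem:gradient} with $4K$ in place of $K$, we find that for $u\leq T$,
\[
\sum_ja_j\big(\partial_jF_{i,\eta}(Y_u)\big)^2\leq4\cdot128\,J\,(4K_i)^2\eta^2=2^{13}JK_i^2\eta^2 .
\]
Thus the continuous martingale $N^{i,\eta}$ has quadratic variation at most $2^{13}JK_i^2\eta^2\tau$ at time $\tau$. The exponential martingale inequality \cite[Chapter IV]{RY} gives
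\[
\Pr\Big(\sup_{t\leq\tau}N_t^{i,\eta}\geq K_i\eta\Big)\leq\exp\Big(-\frac1{2^{14}J\tau}\Big)=\emm^{-8J}\leq\delta^{11}.
\]
If $T\leq\tau$, then one of these $n|\Hc|$ events occurs. Both $n$ and $|\Hc|$ are at most $1/\delta$, so $\Pr(T\leq\tau)\leq\delta^9$.
\end{proof}

\subsection{A dynamics without bottlenecks}

The next lemma gives the Markov chain interpretation mentioned in the introduction. It is not needed for Theorem~\ref{thm:general}.

\begin{lemma}\label{lem:langevin}
Consider a stage from $y$ with admissible $K$. The law of $Y_\tau$ is stationary for the Langevin dynamics
\[
\mathrm{d}Z_t=\big(\tau a\,m(Z_t)-(Z_t-y)\big)\dd t+\sqrt{2\tau a}\dd B_t .
\]
Let $Z$ start from this law, let $Z'$ start from any $z\in\R^n$, and drive both by the same Brownian motion. Then, for all $t\geq0$,
\[
\Eb\|Z_t'-Z_t\|_\infty\leq\emm^{-t/2}\,\Eb\|z-Z_0\|_\infty+3\delta .
\]
\end{lemma}

\begin{proof}
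By Girsanov's theorem and \eqref{eq:second} below, the solution of \eqref{eq:sde} on $[0,\tau]$ has density proportional to $\emm^{\varphi(Y_\tau)}$ with respect to the process without drift. So $Y_\tau$ has density proportional to $\exp\big(\varphi(z)-\sum_iK_i(z_i-y_i)^2/(2\tau)\big)$, which is stationary for the stated dynamics.

The distance $G_t=\|Z_t'-Z_t\|_\infty$ is locally Lipschitz in $t$. If $Z_t$ is $4K$-stable, then \eqref{eq:sandwich} gives $a_i|m_i(Z_t')-m_i(Z_t)|\leq4(G_t+\delta)$. In all cases this quantity is at most $2/\delta$. Let $I_t$ be the indicator that $Z_t$ is not $4K$-stable. Since $\tau\leq1/8$, for almost every $t$ we have
\[
\dot G_t\leq-G_t/2+\delta/2+I_t/\delta .
\]
By stationarity and Theorem~\ref{thm:stable}, $\Eb I_t\leq\delta^9$. Integrating and taking expectations gives the result.
\end{proof}

\section{Proof of the progress theorem}\label{sec:progress}

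\begin{proof}[Proof of Theorem~\ref{thm:progress}]
Let $S=\sum_iK_i$. We first show that
\begin{equation}\label{eq:S}
S\leq8P(y)+8n\delta .
\end{equation}
By admissibility, $S\leq5n\delta+\sum_{\eta\in\Hc}\sum_i\Delta_i(y,2\eta)/\eta$. The two largest scales in $\Hc$ contribute at most $3n\delta$ to the double sum. For every other scale we have $4\eta\in\Hc$. By \eqref{eq:potential}, $D_{4\eta}(y)\geq2\eta\sum_i\Delta_i(y,2\eta)$, so this scale contributes at most $8D_{4\eta}(y)/(4\eta)^2$. Summing proves \eqref{eq:S}.

Next we bound the drift of $P$ at an arbitrary field $z$, with the rates fixed at $a_j=1/K_j$. By Item~\ref{it:gen} of Lemma~\ref{lem:basic} and the Cauchy--Schwarz inequality,
\begin{align*}
\Lc D_\eta(z)&=-\frac12\sum_ja_j\Big[\big(m_j^\eta(z)-m_j(z)\big)^2+\big(m_j(z)-m_j^{-\eta}(z)\big)^2\Big]\\
&\leq-\frac14\sum_j\frac{\Delta_j(z,\eta)^2}{K_j}
\leq-\frac{\big(\sum_j\Delta_j(z,\eta)\big)^2}{4S}
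\leq-\frac{D_\eta(z)^2}{4S\eta^2}.
\end{align*}
The last step uses $D_\eta(z)\leq\eta\sum_j\Delta_j(z,\eta)$. Divide by $\eta^2$, sum over $\eta\in\Hc$, and apply Cauchy--Schwarz again. This gives
\[
\Lc P\leq-\frac{P^2}{4|\Hc|S}.
\]
Let $u(t)=\Eb P(Y_t)$. By Dynkin's formula and Jensen's inequality, $u'\leq-u^2/(4|\Hc|S)$. Therefore
\[
u(\tau)\leq\frac{P(y)}{1+\tau P(y)/(4|\Hc|S)} .
\]
If $P(y)\geq n\delta$, then $S\leq16P(y)$ by \eqref{eq:S}, so $u(\tau)\leq P(y)/(1+2\gamma)\leq(1-\gamma)P(y)$. If $P(y)<n\delta$, then $u(\tau)\leq P(y)\leq(1-\gamma)P(y)+\gamma n\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:range}]
Since $D_\eta\leq2n\eta$, we have $P\leq2n\sum_{\eta\in\Hc}1/\eta\leq4n/\delta$.

For the lower bound, let $e_i$ be the $i$th unit vector and let $r(t)=1-m_i(y+te_i)^2$. By \eqref{eq:second}, $\partial_im_i=1-m_i^2$. Hence $|r'|\leq2r$, and $r(t)\geq\emm^{-2|t|}r(0)$. By monotonicity,
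\[
\Delta_i(y,s)\geq m_i(y+se_i)-m_i(y-se_i)=\int_{-s}^sr(t)\dd t\geq2s\emm^{-2s}\,r(0).
\]
Finally, $1\in\Hc$ and $\int_0^12s\emm^{-2s}\dd s=(1-3\emm^{-2})/2>1/4$. So $P(y)\geq D_1(y)\geq\frac14\sum_i(1-m_i(y)^2)$.
\end{proof}

\section{Simulating a stage in parallel}\label{sec:simulate}

\begin{proof}[Proof of Lemma~\ref{lem:simulate}]
Divide $[0,\tau]$ into $\delta^{-5}$ intervals of equal length $h\leq\delta^5$. Let $\lfloor t\rfloor$ be the left endpoint of the interval containing $t$. Define
\[
Y^{(0)}_t=y+\sqrt a\,B_t,\qquad
Y^{(k+1)}_t=y+\sqrt a\,B_t+a\int_0^t\widetilde m\big(Y^{(k)}_{\lfloor s\rfloor}\big)\dd s .
\]
The algorithm draws $B$ at the grid points and computes the iterates there. Each iterate is obtained from the previous one by one round of queries and a prefix sum. The output is $\widehat Y_\tau$, where $\widehat Y=Y^{(2J+1)}$.

Let $Y$ solve \eqref{eq:sde} with the same $B$. Let $\mathcal E$ be the event that, for all $t\leq\tau$, the field $Y_t$ is $4K$-stable and $\|Y_t-Y_{\lfloor t\rfloor}\|_\infty\leq\delta$. Since $a_i\leq1/\delta$, the second condition holds if no coordinate of $B$ moves by more than $\delta^2$ from the left endpoint of an interval. This fails with probability at most $4n\delta^{-5}\emm^{-1/(2\delta)}\leq\delta^9$. Together with Theorem~\ref{thm:stable}, this gives $\Pr(\mathcal E)\geq1-2\delta^9$.

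\emph{Contraction.} Let $d_k=\sup_{t\leq\tau}\|Y_t^{(k)}-Y_t\|_\infty$, so that $d_0\leq1/\delta$. On $\mathcal E$, the point $Y^{(k)}_{\lfloor s\rfloor}$ is within $d_k+\delta$ of $Y_s$. By \eqref{eq:sandwich}, stability, and the bound $\delta^2\leq K_i\delta$,
\[
\big|\widetilde m_i(Y^{(k)}_{\lfloor s\rfloor})-m_i(Y_s)\big|\leq4K_i(d_k+\delta)+K_i\delta .
\]
Multiplying by $a_i=1/K_i$ and integrating gives $d_{k+1}\leq\tau(4d_k+5\delta)\leq(d_k+\delta)/2$. Hence, on $\mathcal E$, we have $d_k\leq2^{-k}/\delta+\delta\leq2\delta$ for $k\geq2J$.

\emph{Total variation.} The process $\widehat Y$ satisfies $\mathrm{d}\widehat Y_t=a\,b_t\dd t+\sqrt a\dd B_t$, where $b_t=\widetilde m(Y^{(2J)}_{\lfloor t\rfloor})$. The drift $b$ is bounded, and it is adapted to the filtration generated by $B$ and the oracle's coins. By Girsanov's theorem \cite[Chapter VIII]{RY} and the data processing inequality, the relative entropy of the law of $\widehat Y_\tau$ with respect to the law of $Y_\tau$ is at most
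\begin{equation}\label{eq:KL}
\frac12\,\Eb\int_0^\tau\sum_ia_i\big(b_{t,i}-m_i(\widehat Y_t)\big)^2\dd t .
\end{equation}
On $\mathcal E$, both $Y^{(2J)}_{\lfloor t\rfloor}$ and $\widehat Y_t$ are within $3\delta$ of $Y_t$. So \eqref{eq:sandwich} gives
\[
|b_{t,i}-m_i(\widehat Y_t)|\leq12K_i\delta+\delta^2\leq13K_i\delta.
\]
This difference is also at most $2$. Thus each summand in \eqref{eq:KL} is at most $26\delta$ on $\mathcal E$, and it is always at most $4/\delta$. It follows that \eqref{eq:KL} is at most $\frac12\tau n(26\delta+8\delta^8)\leq n\delta$. Pinsker's inequality completes the proof.
\end{proof}

\section{Proof of Corollary~\ref{cor:equiv}}\label{sec:cor}

\begin{proof}
Suppose that the partition function has an $\RNC$ approximation scheme. Doubling $\lambda_e$ multiplies the partition function by $1+\Pr(e\in F)$. So a marginal query can be answered by $n+1$ parallel calls to the scheme, on the same graph. By taking medians of repeated calls, we can ensure that all answers in a run of the sampler are accurate except with probability $\epsilon/2$. The queried weights $\lambda_e\emm^{2y_e}$ have $\|y\|_\infty\leq(n/\epsilon)^{O(1)}$, so they can be replaced by sufficiently close rationals of polynomial length. Theorem~\ref{thm:general}, with error $\epsilon/2$, now gives an $\RNC$ sampler.

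Conversely, suppose that there is an $\RNC$ sampler. Removing an edge from $F$ increases $c(F)$ by at most one. Hence
\[
0\leq\varphi(\Lambda\one)-\big(\log w(\one)+n\Lambda\big)\leq\sum_eq\emm^{-2\Lambda}/\lambda_e ,
\]
and this is at most $\epsilon/8$ for some $\Lambda$ that is polynomial in the input length and $\log(1/\epsilon)$. Also,
\[
\varphi(0)=\varphi(\Lambda\one)-\int_0^\Lambda\sum_em_e(s\one)\dd s .
\]
The integrand is monotone and lies in $[-n,n]$, so a Riemann sum with spacing at most $\epsilon/(16n)$ has error at most $\epsilon/8$. Each value of the integrand can be estimated within $\epsilon/(8\Lambda)$ from polynomially many samples, and all of these samples can be drawn in parallel. This approximates $\varphi(0)$ within $3\epsilon/8$, and hence the partition function within relative error $\epsilon$.
\end{proof}

For the planar example, when $q=2$ the partition function equals
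\[
2^{|V|}\prod_{e}\Big(1+\frac{\lambda_e}2\Big)\sum_{F\text{ even}}\ \prod_{e\in F}\frac{\lambda_e}{2+\lambda_e},
\]
where the sum is over the edge sets in which all degrees are even. For planar $G$, this sum is a weighted count of the perfect matchings of a planar graph \cite{Fisher}. Its square is therefore a determinant \cite{Kasteleyn}, and it can be computed in $\NC$ \cite{Csanky,Vazirani}. So Corollary~\ref{cor:equiv} applies.

\appendix

\section{Monotonicity and the generator}\label{app:basic}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
The FKG inequality states that increasing functions are non-negatively correlated under a log-supermodular measure, where zero weights are allowed \cite{FKG,AD}. Each $\pi_y$ is log-supermodular, so $\partial_jm_i(y)=\Cov_{\pi_y}(X_i,X_j)\geq0$. This proves Item~\ref{it:mono}.

Since $x_j^2=1$, we have
\begin{equation}\label{eq:second}
\partial_j^2\varphi=1-m_j^2 .
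\end{equation}
Also $\partial_j\pi_y(x)=(x_j-m_j)\pi_y(x)$, and so
\[
\partial_j^2\pi_y(x)=\big((x_j-m_j)^2-(1-m_j^2)\big)\pi_y(x)=-2m_j\,\partial_j\pi_y(x).
\]
Thus $\Lc$ annihilates the bounded function $y\mapsto\pi_y(x)$, which proves Item~\ref{it:mart}.

Multiplying the last display by $x_i$ and summing over $x$ gives $\partial_j^2m_i=-2m_j\partial_jm_i$. At the point $y+s\one$, this reads $\partial_j^2m_i^s=-2m_j^s\partial_jm_i^s$, and the first identity in Item~\ref{it:gen} follows. Finally, by \eqref{eq:second},
\[
\Lc\varphi^s=\sum_ja_j\Big(\frac{1-(m_j^s)^2}{2}+m_jm_j^s\Big).
\]
Subtracting the same expression with $s=0$ gives the second identity.
\end{proof}

\section{Bounded fields and finite precision}\label{app:precision}

The algorithm aborts if some coordinate of a Brownian motion exceeds $\delta^{-1/2}$ in absolute value at a grid point. Over all $R$ stages, this has probability at most $\delta$. Otherwise, every Picard iterate stays within $2/\delta$ of the field at the start of its stage. So every query has maximum norm at most $(2R+4)/\delta\leq\delta^{-2}$.

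Since $|\partial_jm_i|\leq1$, rounding a query to the nearest multiple of $\delta^3$ in each coordinate changes $m$ by at most $n\delta^3\leq\delta^2/4$. We round each query in this way, ask for accuracy $\delta^2/4$, and round the answer to $O(J)$ bits. The result is an oracle with accuracy $\delta^2$, so our analysis applies to the real-number algorithm that uses it.

Now perform the arithmetic, and generate the Gaussian increments, with $CJ$ bits of precision, where $C$ is a large absolute constant. As long as the rounded queries have agreed with those of the real-number algorithm, the oracle's answers and the vectors $K$ agree as well. The next unrounded queries then differ by at most $\delta^{C/2}$.

The queries at the initial field $0$ and its shifts are computed exactly. For any other query, condition on everything that precedes the last Brownian increment on which it depends. Each coordinate is then Gaussian with variance at least $h\delta/3$, because $K_i\leq3/\delta$. So it lies within $\delta^{C/2}$ of a rounding boundary with probability at most $\delta^{C/2-O(1)}$. There are $\delta^{-O(1)}$ such coordinates in total. For $C$ large, the two algorithms therefore make the same queries and give the same output except with probability $\delta$.

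Between rounds, the algorithm generates Gaussian variables and computes maxima and prefix sums of $\delta^{-O(1)}$ numbers with $O(J)$ bits each. This takes $J^{O(1)}$ time on $\delta^{-O(1)}$ processors.

\end{document}
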